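\documentclass[a4paper,fleqn]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title[Minimal spectral points and $p$-adic bounds]{Minimal spectral points and $p$-adic bounds\\ on the Shannon capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zuiddam (Combinatorica 2019) expressed the Shannon capacity as a minimum over the asymptotic spectrum of graphs. We determine exactly which part of the spectrum this formula needs: up to closure, it is the set of points that satisfy a self-duality identity. As a consequence, the lexicographic product and the strong product of two graphs have equal capacity. We then construct a continuum of new spectral points, the $p$-adic Haemers bounds. For every $\eps>0$ they show that certain explicit $n$-vertex graphs have capacity at most $n^{\eps}$, while the Lov\'asz theta number, the fractional Haemers bounds over all fields, and all interpolations between these are at least $n^{1-\eps}$.
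\end{abstract}

\maketitle

\section{Introduction}

\subsection{Shannon capacity and the asymptotic spectrum}
We study the Shannon capacity \cite{Shannon} through its dual description. All graphs are finite, simple and nonempty, and $|G|$ denotes the number of vertices of $G$. For vertices $u,v$ we write $u\perp v$ if they are distinct and not adjacent. The strong product $G\boxtimes H$ and the lexicographic product $G\circ H$ both have vertex set $V(G)\times V(H)$, with
\begin{align*}
(g,h)\perp(g',h')\text{ in }G\boxtimes H&\iff g\perp g'\text{ or }h\perp h',\\
(g,h)\perp(g',h')\text{ in }G\circ H&\iff g\perp g'\text{ or }(g=g'\text{ and }h\perp h').
\end{align*}
We write $G^N$ for the $N$th strong power, $G^{\sqcup m}$ for $m$ disjoint copies, $\overline G$ for the complement, and $\alpha(G)$ for the independence number. The Shannon capacity is
\[
\Theta(G)\coloneqq\lim_{N\to\infty}\alpha(G^N)^{1/N}.
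\]

Write $G\leqslant H$ if some map $V(G)\to V(H)$ preserves $\perp$. Write $G\lesssim H$ if $G^N\leqslant(H^N)^{\sqcup x_N}$ for all $N$, for some integers $x_N$ with $x_N^{1/N}\to1$. The \emph{asymptotic spectrum of graphs} $\X$ consists of the maps $\phi:\{\text{graphs}\}\to\RR_{\geq0}$, called \emph{spectral points}, that satisfy
\begin{enumerate}[label=\upshape(\arabic*)]
\item $\phi(G)\leq\phi(H)$ whenever $G\leqslant H$,
\item $\phi(G\sqcup H)=\phi(G)+\phi(H)$,
\item $\phi(G\boxtimes H)=\phi(G)\phi(H)$,
\item $\phi(K_1)=1$.
\end{enumerate}
Building on Strassen's theory \cite{Strassen}, Zuiddam \cite[Theorem~1.1]{Zuiddam} proved that
\begin{gather}
G\lesssim H\iff\forall\phi\in\X\ \ \phi(G)\leq\phi(H),\tag{Z1}\label{Z1}\\
\Theta(G)=\min_{\phi\in\X}\phi(G).\tag{Z2}\label{Z2}
\end{gather}
We give $\X$ the pointwise order and the topology of pointwise convergence. It is compact, being closed in $\prod_G[1,|G|]$.

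\subsection{Result: a sharp dual characterisation}
Our first result adds a fifth axiom, shows that \eqref{Z2} remains true, and shows that nothing more can be removed from the spectrum.

\begin{theorem}\label{th:main}
Let $\X_0$ be the set of all $\phi\in\X$ such that
\begin{enumerate}[label=\upshape(\arabic*),start=5]
\item $\phi(G)\cdot\lim_{N\to\infty}\phi\bigl(\overline{G^N}\bigr)^{1/N}=|G|$ for every vertex-transitive graph $G$.
\end{enumerate}
Then the following hold.
\begin{enumerate}[label=\upshape(\roman*)]
\item $\Theta(G\boxtimes K)\leq\Theta(H\boxtimes K)$ for all graphs $K$ iff $\phi(G)\leq\phi(H)$ for all $\phi\in\X_0$.
\item $\Theta(G)=\min_{\phi\in\X_0}\phi(G)$ for every graph $G$.
\item A set $Y\subseteq\X$ satisfies $\Theta(G)=\inf_{\phi\in Y}\phi(G)$ for all $G$ iff the closure of $Y$ contains $\X_0$.
\item $\X_0$ is the set of minimal elements of $\X$, and it is not dense in $\X$. Every $\phi\in\X_0$ satisfies $\phi(G\circ H)=\phi(G)\phi(H)$ for all $G,H$.
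\end{enumerate}
\end{theorem}

\begin{remark}
Since $\overline{G\boxtimes H}\leqslant\overline G\boxtimes\overline H$, Fekete's lemma shows that the limit in (5) exists and is an infimum. The Lov\'asz theta number $\vartheta$ lies in $\X_0$, because $\vartheta(G)\vartheta(\overline G)=|G|$ for vertex-transitive $G$ \cite{Lovasz}. Thus an asymptotic form of Lov\'asz's identity characterises the spectral points that cannot be improved.
\end{remark}

Statements (ii) and (iv) immediately give the following.

\begin{corollary}\label{cor:lex}
$\Theta(G\circ H)=\Theta(G\boxtimes H)$ for all graphs $G$ and $H$.
\end{corollary}

The relation between these two capacities is posed as an open problem by Sason~\cite{Sason}.

\subsection{New elements in the asymptotic spectrum of graphs}
Do the known spectral points already determine $\Theta$? The list in \cite{Zuiddam} consists of $\vartheta$, the fractional Haemers bounds $\R_f^\FF$ over fields $\FF$ \cite{Haemers,Blasiak,BukhCox}, and two points above $\vartheta$, namely the fractional clique cover number and the complement of the fractional orthogonal rank. Later additions include the tracial Haemers bound \cite{GGL}, which lies below $\R_f^{\mathbb C}$, and the R\'enyi points \cite{MD}, which lie above $\vartheta$. To compare with all of these at once, put
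\begin{align*}
\mathbf C&\coloneqq\{\phi\in\X:\phi\leq\eta\text{ or }\phi\geq\eta,\text{ for $\eta=\vartheta$ or some $\eta=\R_f^\FF$}\},\\
\beta(G)&\coloneqq\inf_{\phi\in\mathbf C}\phi(G).
\end{align*}
Vrana \cite{Vrana} produces further points by interpolation (see also \cite{VZ}). On a vertex-transitive graph an interpolated point is a weighted geometric mean of the original points. So on such graphs $\beta$ is also a lower bound for all interpolations of elements of~$\mathbf C$, and for all limits of these. This covers every explicit spectral point in the literature that we know of.

In Section~\ref{sec:padic} we define the \emph{$p$-adic Haemers bound} $\R^{p,c}$ for a prime $p$ and a real number $0<c<1$.

\begin{theorem}\label{th:padic}
Let $p$ be a prime and let $0<c<1$.
\begin{enumerate}[label=\upshape(\roman*)]
\item $\R^{p,c}\in\X$.
\item If $(p',c')\neq(p,c)$, then no spectral point lies below both $\R^{p,c}$ and $\R^{p',c'}$.
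\item The ratio $\beta(G)/\R^{p,c}(G)$ is unbounded on vertex-transitive graphs $G$.
\end{enumerate}
\end{theorem}

Choosing a minimal point below each $\R^{p,c}$ gives a continuum of elements of $\X_0$, none of which is a limit of interpolations of elements of $\mathbf C$. So the answer to the question above is no. In fact the gap is almost as large as it can be.

\begin{theorem}\label{th:gap}
For every prime $p$ and every $\eps>0$ there are arbitrarily large explicit vertex-transitive graphs $G$ such that, for a suitable $c=c(G)$,
\[
\Theta(G)\leq\R^{p,c}(G)\leq|G|^{\eps}\qquad\text{and}\qquad\beta(G)\geq|G|^{1-\eps}.
\]
\end{theorem}

The reason is that a field must either treat $p$ as zero or invert it, whereas $\R^{p,c}$ can do both, at different scales. On a graph with at most $1/c$ vertices it exceeds the Haemers bound over $\FF_p$ by at most one. On graphs of any size it can divide by $p$ at the fixed cost $1/c$. We combine a high power of a small graph of the first kind with one large graph of the second kind.

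A recent preprint \cite{EA} gives a new upper bound on the entanglement-assisted capacity $\Theta_*$, and hence on $\Theta$, which can be smaller than $\vartheta$. Section~\ref{sec:example} gives graphs on which a $2$-adic bound is polynomially smaller than both $\beta$ and $\Theta_*$, and so beats every bound of that kind as well.

\subsection{Earlier work}
The closest precedent for Theorem~\ref{th:main} is the identity $\vartheta(G)=\sup_K\alpha(G\boxtimes K)/\vartheta(K)$ of Ac\'in, Duan, Roberson, Sainz and Winter \cite{ADRSW}, which expresses the minimality of the single point $\vartheta$. Vrana \cite{Vrana} introduced complementary functions of spectral points and characterised multiplicativity under $\circ$. We use his reduction to vertex-transitive graphs by the method of types. Taking a disjoint union to control one spectral point on several graphs at once is an idea that appears in \cite{WZ}.

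Our proof that $\R^{p,c}$ is multiplicative follows the block matrix argument of Bukh and Cox \cite{BukhCox}, which Fritz \cite{Fritz} put in a general setting. The new ingredient is the rank function to which we apply it. Valuations were used earlier in the linear algebra method for set systems \cite{BFKS}. The building blocks for Theorem~\ref{th:gap} are versions of the Frankl--Wilson graphs \cite{FW}, and bounding a graph and its complement in different characteristics is the method of Alon \cite{Alon}. Lemma~\ref{lem:theta} is an analogue of an estimate of Linz \cite{Linz} for set systems.

\section{Minimal spectral points}\label{sec:minimal}

Every $\phi\in\X$ satisfies $\alpha\leq\phi$. The diagonal of $G\boxtimes\overline G$ is independent, so
\begin{equation}\label{eq:diag}
\phi(G)\phi(\overline G)\geq|G|.\tag{2.1}
\end{equation}
We use the following construction twice. Given graphs $G_1,\dots,G_s$ and positive reals $\lambda_1,\dots,\lambda_s$, put $L=\max_i\lambda_i$ and
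\[
U_N=\bigsqcup_{i=1}^s(G_i^N)^{\sqcup w_i},\qquad w_i=\lceil(L/\lambda_i)^N\rceil.
\]
Then, for every $\psi\in\X$,
\begin{equation}\label{eq:union}
\sum_iw_i\lambda_i^N\leq2sL^N\qquad\text{and}\qquad\psi(U_N)\geq L^N\max_i\bigl(\psi(G_i)/\lambda_i\bigr)^N.\tag{2.2}
\end{equation}

\begin{lemma}\label{lem:test}
Let $\phi\in\X$ be minimal, let $G$ be a graph and let $\lambda>0$. If $\alpha(G^N\boxtimes K)\leq\lambda^N\phi(K)$ for all $N\geq1$ and all graphs $K$, then $\phi(G)\leq\lambda$.
\end{lemma}

\begin{proof}
Put $G_1=G$ and $\lambda_1=\lambda$. Let $G_2,G_3,\dots$ list all graphs, and put $\lambda_i=\phi(G_i)$ for $i\geq2$. The hypothesis and $\alpha\leq\phi$ give
\[
\alpha(G_1^{a_1}\boxtimes\dots\boxtimes G_s^{a_s})\leq\lambda_1^{a_1}\cdots\lambda_s^{a_s}
\]
for all integers $a_i\geq0$. Form $U_N$ from the first $s$ graphs, with $N=s$. Expand the powers of $U_N$ and use that $\alpha$ is additive under $\sqcup$. This gives $\Theta(U_N)\leq\sum_iw_i\lambda_i^N$. By \eqref{Z2} and \eqref{eq:union} there is $\psi_s\in\X$ with $\psi_s(G_i)\leq(2s)^{1/s}\lambda_i$ for all $i\leq s$. A cluster point $\psi$ of the sequence $(\psi_s)$ satisfies $\psi\leq\phi$ and $\psi(G)\leq\lambda$. Minimality gives $\psi=\phi$.
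\end{proof}

\begin{lemma}\label{lem:lex}
If $\phi\in\X$ is minimal, then $\phi(G\circ H)=\phi(G)\phi(H)$ for all $G,H$.
\end{lemma}

\begin{proof}
The inequality $\leq$ holds because $G\circ H\leqslant G\boxtimes H$. For the converse, let $S$ be a maximum independent set in $G^N\boxtimes K$. For $(g,k)\in S$ and $h\in V(H)^N$ consider the map
\[
((g,k),h)\mapsto((g_1,h_1),\dots,(g_N,h_N),k).
\]
Images that come from different elements of $S$ are in relation $\perp$, since $S$ is independent. Images that come from the same element are in relation $\perp$ if $h\perp h'$. Hence $(H^N)^{\sqcup|S|}\leqslant(G\circ H)^N\boxtimes K$, and so
\[
\alpha(G^N\boxtimes K)\leq\bigl(\phi(G\circ H)/\phi(H)\bigr)^N\phi(K).
\]
Now apply Lemma~\ref{lem:test}.
\end{proof}

\begin{lemma}\label{lem:selfdual}
A point $\phi\in\X$ is minimal if and only if $\phi\in\X_0$.
\end{lemma}

\begin{proof}
For vertex-transitive $G$ write $\mu_\phi(G)$ for the limit in (5). By \eqref{eq:diag} we always have $\phi(G)\mu_\phi(G)\geq|G|$.

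Let $\phi$ be minimal. We claim that, for vertex-transitive $G$ and any $K$,
\begin{equation}\label{eq:vt}
\alpha(G\boxtimes K)\,\phi(\overline G)\leq|G|\,\phi(K).\tag{2.3}
\end{equation}
Let $S$ be a maximum independent set in $G\boxtimes K$ and let $\Pi$ be the automorphism group of $G$. View $\Pi\times V(K)$ as the vertex set of $K^{\sqcup|\Pi|}$. By transitivity each set
\[
F_g=\{(\pi,k):(\pi g,k)\in S\},\qquad g\in V(G),
\]
has size $m=|\Pi||S|/|G|$. Map $\{g\}\times\{1,\dots,m\}$ bijectively onto $F_g$. Consider two vertices $(g,i)\perp(g',i')$ of $\overline G\circ\overline{K_m}$, with images $(\pi,k)$ and $(\pi',k')$. If $\pi\neq\pi'$, the images lie in different copies of $K$. If $\pi=\pi'$, then $(\pi g,k)$ and $(\pi g',k')$ are distinct elements of $S$ whose first coordinates are equal or adjacent in $G$, so $k\perp k'$. Therefore $\overline G\circ\overline{K_m}\leqslant K^{\sqcup|\Pi|}$. Lemma~\ref{lem:lex} gives $m\phi(\overline G)\leq|\Pi|\phi(K)$, which is \eqref{eq:vt}.

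Apply \eqref{eq:vt} to $G^N$. Since the limit $\mu_\phi(G)$ is an infimum, we get $\alpha(G^N\boxtimes K)\leq(|G|/\mu_\phi(G))^N\phi(K)$. Lemma~\ref{lem:test} gives $\phi(G)\mu_\phi(G)\leq|G|$. Thus $\phi\in\X_0$.

Conversely, let $\phi\in\X_0$ and let $\psi\in\X$ with $\psi\leq\phi$. For vertex-transitive $G$,
\[
\psi(G)\geq|G|/\mu_\psi(G)\geq|G|/\mu_\phi(G)=\phi(G).
\]
Now let $G$ be arbitrary. Under permutation of the coordinates, $V(G)^N$ has at most $(N+1)^{|G|}$ orbits $T$. Each induces a vertex-transitive graph $G^N[T]$, and $G^N[T]\leqslant G^N\leqslant\bigsqcup_TG^N[T]$. Hence
\[
\phi(G)^N\leq\sum_T\phi(G^N[T])\leq\sum_T\psi(G^N[T])\leq(N+1)^{|G|}\psi(G)^N.
\]
Letting $N\to\infty$ shows that $\psi=\phi$.
\end{proof}

The next lemma says that a minimal point can be singled out, up to any given neighbourhood, by one graph.

\begin{lemma}\label{lem:expose}
Let $\phi\in\X$ be minimal, let $O\subseteq\X$ be an open set containing $\phi$, and let $C>0$. There is a graph $K$ with $\psi(K)\geq C\phi(K)$ for all $\psi\in\X\setminus O$.
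\end{lemma}

\begin{proof}
We may assume $O\neq\X$. By minimality, every $\psi\notin O$ exceeds $\phi$ on some graph. By compactness there are $G_1,\dots,G_s$ and $\delta>0$ with $\max_i\psi(G_i)/\phi(G_i)\geq1+\delta$ for all $\psi\notin O$. Form $U_N$ with $\lambda_i=\phi(G_i)$. By \eqref{eq:union} we have $\psi(U_N)/\phi(U_N)\geq(1+\delta)^N/(2s)$ for $\psi\notin O$. Take $K=U_N$ with $N$ large.
\end{proof}

It remains to see that Lemma~\ref{lem:lex} does not extend to all of $\X$.

\begin{lemma}\label{lem:nonlex}
Let $m=3^{100}$. Some $\phi\in\X$ satisfies $\phi(C_5\circ\overline{K_m})<m\,\phi(C_5)$.
\end{lemma}

\begin{proof}
Put $G=C_5^{\sqcup m}$ and $H=C_5\circ\overline{K_m}$, and suppose there is no such $\phi$. By \eqref{Z1} there are $\perp$-preserving maps $f:G^N\to(H^N)^{\sqcup x_N}$ with $x_N^{1/N}\to1$. If $f(u),f(v)$ are equal or adjacent, then so are $u,v$. In particular the fibres of $f$ are cliques, so they have size at most $2^N$. Hence the image of $f$ meets some copy of $H^N$ in a set $S$ with
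\[
|S|\geq(5m/2)^N/x_N.
\]
Closed neighbourhoods in $G^N$ have size $3^N$, so each $x\in S$ is equal or adjacent to at most $3^N$ elements of $S$.

Let $A$ be the adjacency matrix of $C_5$. Its least eigenvalue is $-\tau$, where $\tau=(1+\sqrt5)/2$. With $J_m$ the all-ones matrix, $W=I+(\tau m)^{-1}A\otimes J_m$ is positive semidefinite, and the all-ones vector is an eigenvector with eigenvalue $1+2/\tau=\sqrt5$. Therefore
\[
\sum_{x,y\in S}(W^{\otimes N})_{xy}\geq|S|^2/(\sqrt5\,m)^N.
\]
The entry $(W^{\otimes N})_{xy}$ is zero if $x\perp y$. Otherwise it is $(\tau m)^{-d}$, where $d$ is the number of coordinates in which $x$ and $y$ differ. Fix $x\in S$. The $y\in S$ with $d\geq N/100$ contribute at most $3^Nm^{-N/100}=1$. Since $H$ is $2m$-regular, the others contribute at most
\[
\sum_{d<N/100}\binom Nd2^d\leq100^{N/100}(1+2/100)^N\leq1.07^N.
\]
Thus $|S|\leq2(1.07\sqrt5\,m)^N$. As $1.07\sqrt5<5/2$, this is a contradiction for large $N$.
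\end{proof}

\begin{proof}[\upshape\bfseries Proof of Theorem~\ref{th:main}]
Statement (iv) follows from Lemmas~\ref{lem:lex}, \ref{lem:selfdual} and~\ref{lem:nonlex}, because multiplicativity under $\circ$ is a closed condition.

By compactness every chain in $\X$ has a lower bound. By Zorn's lemma every spectral point therefore lies above a minimal one. With \eqref{Z2} this gives (ii).

The ``if'' parts of (i) and (iii) follow from (ii). Suppose that $\phi\in\X_0$ is not in the closure of $Y$. Lemma~\ref{lem:expose} gives a graph $K$ with $\psi(K)\geq2\phi(K)\geq2\Theta(K)$ for all $\psi\in Y$. This proves (iii).

Finally, suppose that $\phi(G)>\phi(H)$ for some $\phi\in\X_0$. Apply Lemma~\ref{lem:expose} with $O=\{\psi:\psi(G)>\psi(H)\}$ and $C=|G|+1$. Every $\psi\notin O$ has $\psi(G\boxtimes K)\geq C\phi(K)>\phi(G\boxtimes K)$. So the minimum in \eqref{Z2} for $G\boxtimes K$ is attained at some $\psi\in O$, and
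\[
\Theta(G\boxtimes K)=\psi(G)\psi(K)>\psi(H)\psi(K)\geq\Theta(H\boxtimes K).
\]
This proves (i).
\end{proof}

\section{The $p$-adic Haemers bounds}\label{sec:padic}

Fix a prime $p$ and $0<c<1$. Let $v(a)$ be the $p$-adic valuation of the integer $a$, and put $c^{v(0)}=0$. By the Smith normal form, an integer matrix $A$ can be made diagonal by invertible integer row and column operations. If $d_1,d_2,\dots$ are the entries of any such diagonal form, we put
\[
\rho(A)\coloneqq\sum_ic^{v(d_i)}.
\]

\begin{lemma}\label{lem:rho}
The number $\rho(A)$ is well defined, and it is positive if $A\neq0$. For integer matrices of suitable sizes,
\begin{enumerate}[label=\upshape(\roman*)]
\item $\rho(UAV)\leq\rho(A)$,
\item $\rho(A\oplus B)=\rho(A)+\rho(B)$ and $\rho(A\otimes B)=\rho(A)\rho(B)$,
\item $\rho(A+B)\leq\rho(A)+\rho(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p^{\ell_j(A)}$ be the size of the image of $A$ as a linear map over $\ZZ/p^j\ZZ$. Then $\ell_j(A)=\sum_i\max(j-v(d_i),0)$. Since $\sum_{j>e}(j-e)c^{j-1}=c^e/(1-c)^2$, we obtain
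\[
\rho(A)=(1-c)^2\sum_{j\geq1}c^{j-1}\ell_j(A).
\]
So $\rho(A)$ does not depend on the diagonal form. Positivity is clear, and (i) follows from $\ell_j(UAV)\leq\ell_j(A)$. For (ii), diagonalise $A$ and $B$ and use $v(ab)=v(a)+v(b)$. For (iii), write $A+B=(I\ \,I)(A\oplus B)(I\ \,I)^{\mathsf T}$.
\end{proof}

\begin{definition}
Let $M=(M_{uw})_{u,w\in V(G)}$ be an integer block matrix whose diagonal blocks are square, of arbitrary sizes. We say that $M$ \emph{fits} $G$ if $M_{uu}\neq0$ for all $u$, and $M_{uw}=0$ whenever $u\perp w$. Put $\delta(M)=\min_u\rho(M_{uu})$ and
\[
\R^{p,c}(G)\coloneqq\inf\{\rho(M)/\delta(M):M\text{ fits }G\}.
\]
\end{definition}

The diagonal blocks need not be invertible modulo $p$. This freedom is what makes the bound new.

\begin{proof}[\upshape\bfseries Proof of Theorem~\ref{th:padic}(i)]
Write $\R=\R^{p,c}$. Clearly $\R(K_1)=1$.

Let $f:V(G)\to V(H)$ preserve $\perp$ and let $M$ fit $H$. Then $M'=(M_{f(u)f(w)})$ fits $G$ and $\delta(M')\geq\delta(M)$. It arises from $M$ by selecting and repeating rows and columns, so $\rho(M')\leq\rho(M)$. Thus $\R(G)\leq\R(H)$.

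A matrix that fits $G\sqcup H$ has the form $M\oplus M'$, where $M$ fits $G$ and $M'$ fits $H$. Its value of $\delta$ is $\min(\delta(M),\delta(M'))$, so $\R(G\sqcup H)\geq\R(G)+\R(H)$. Conversely, given such $M$ and $M'$, let $D$ and $D'$ be diagonal blocks that attain $\delta(M)$ and $\delta(M')$. Then $(M\otimes D')\oplus(M'\otimes D)$ fits $G\sqcup H$ with ratio $\rho(M)/\delta(M)+\rho(M')/\delta(M')$. So $\R$ is additive.

The matrix $M\otimes M'$ fits $G\boxtimes H$, which gives $\R(G\boxtimes H)\leq\R(G)\R(H)$. Conversely, let $P$ fit $G\boxtimes H$. Group its blocks according to the $G$-coordinate into larger blocks $P^{gg'}$. With this block structure $P$ fits $G$. Each $P^{gg}$, with its original blocks, fits $H$. Hence
\[
\rho(P)\geq\R(G)\min_g\rho(P^{gg})\geq\R(G)\R(H)\,\delta(P).
\]
So $\R$ is multiplicative.
\end{proof}

A $V(G)\times V(G)$ matrix over a field $\FF$ fits $G$ if its diagonal entries are nonzero and it vanishes at all pairs $u\perp w$. The rank of such a matrix is at least $\R_f^\FF(G)$. Apart from $\R^\FF_f\in\X$, this is all we need about the fractional Haemers bound.

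\begin{lemma}\label{lem:lift}
If a matrix of rank $r$ over $\FF_p$ fits $G$, then $\R^{p,c}(G)\leq r+c\,|G|$.
\end{lemma}

\begin{proof}
Lift the matrix to an integer matrix $M$, lifting zeros to zeros. Then $\delta(M)=1$, and exactly $r$ entries of a diagonal form of $M$ are not divisible by $p$.
\end{proof}

\section{Comparison with the known elements}\label{sec:compare}

Fix a prime $p$. We say that $\R_f^\FF$ has \emph{type I} if $\FF$ has characteristic $p$. The other fractional Haemers bounds and $\vartheta$ have \emph{type II}. Every $\phi\in\mathbf C$ is comparable with some $\eta$ of type I or II, and then
\begin{equation}\label{eq:lower}
\phi(G)\geq|G|/\eta(\overline G).\tag{4.1}
\end{equation}
Indeed, apply \eqref{eq:diag} to $\eta$ if $\phi\geq\eta$, and to $\phi$ if $\phi\leq\eta$.

\subsection{Graphs defined by difference patterns}
Write $[n]=\{1,\dots,n\}$. For $x,x'\in[n]^k$ let $D(x,x')=\{i:x_i\neq x'_i\}$. Let $\T$ be a nonempty family of nonempty subsets of $[k]$. Define $A_n(\T)$ on the vertex set $[n]^k$ by joining $x$ and $x'$ when $D(x,x')\in\T$, and let $B_n(\T)$ be its complement. Both graphs are vertex-transitive. The words that are constant on a fixed $T\in\T$ and equal to $1$ elsewhere show that $\alpha(B_n(\T))\geq n$.

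For $U\subseteq[k]$ let $E_U$ be the matrix whose $(x,x')$ entry is $1$ if $x$ and $x'$ agree on $U$, and $0$ otherwise.

\begin{lemma}\label{lem:poly}
Suppose that $\sum_Ua_UE_U$, with $a_U\in\ZZ$, fits a graph $G$ on $[n]^k$. Let $a=\sum_Ua_U$ be its diagonal entry. Then
\[
\R^{p,c}(G)\leq c^{-v(a)}\sum_Uc^{v(a_U)}n^{|U|}.
\]
If $a\neq0$ in a field $\FF$, then $\R_f^\FF(G)\leq\sum n^{|U|}$, summed over the $U$ with $a_U\neq0$ in $\FF$.
\end{lemma}

\begin{proof}
The matrix $E_U$ is an identity matrix of order $n^{|U|}$ with repeated rows and columns. Both $\rho$ and rank are subadditive.
\end{proof}

\begin{lemma}\label{lem:theta}
If $\T$ is an antichain, then $\vartheta(B_n(\T))\leq3|\T|n$ for all large $n$.
\end{lemma}

\begin{proof}
We use that $\vartheta(G)$ is at most the largest eigenvalue of any real symmetric matrix that equals $1$ on the diagonal and at all pairs $u\perp w$ \cite{Lovasz}.

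Put $y=1/(n-1)$. Let $Z_U$ be the matrix with entries $(-y)^{|D(x,x')\cap U|}$. It is a Kronecker product of copies of $J_n$ and $y(nI-J_n)$, so it is positive semidefinite. For each $T\in\T$ pick $i_T\in T$, write $T^{\mathsf c}=[k]\setminus T$, and consider
\[
Q=\sum_{T\in\T}\bigl(Z_{T^{\mathsf c}\cup\{i_T\}}+y\gamma_TZ_{T^{\mathsf c}}\bigr)
\]
with real unknowns $\gamma_T$. We want $Q_{xx'}=-y/2$ whenever $D(x,x')\in\T$. With $j(S,T)=|S\cap(T^{\mathsf c}\cup\{i_T\})|$, this is the linear system
\[
\sum_{T\in\T}(-y)^{|S\setminus T|}\gamma_T=-\frac12+\sum_{T\in\T}(-y)^{j(S,T)-1}\qquad(S\in\T).
\]
We have $j(S,S)=1$, and $j(S,T)\geq|S\setminus T|\geq1$ for $S\neq T$. So as $n\to\infty$ the matrix of the system tends to the identity, and each right-hand side tends to a number that is at least $1/2$. For large $n$ there is therefore a positive solution, bounded in $n$.

Then $Q$ is positive semidefinite with constant diagonal $d=|\T|+O(y)$. The matrix $(1+2d/y)I-(2/y)Q$ shows that $\vartheta(B_n(\T))\leq1+2d/y=2|\T|n+O(1)$.
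\end{proof}

\subsection{Detecting $p$ and $c$}
The next family encodes the number $p^e$ with only $(p+1)e$ coordinates.

\begin{lemma}\label{lem:chain}
Let $e\geq1$ and $k=(p+1)e$. There is a family $\T_e$ of subsets of $[k]$ such that $A_n=A_n(\T_e)$ and $B_n=B_n(\T_e)$ have the following properties, for all $c,c'\in(0,1)$.
\begin{enumerate}[label=\upshape(\roman*)]
\item $\R^{p,c}(A_n)\leq c^en^{k-1}+2^kn^{k-2}$.
\item $\eta(A_n)\leq2^kn^{k-2}$ for all $\eta$ of type I.
\item $\R^{p,c}(B_n)\leq c^{-e}(kn+1)$, and $\R^{p',c'}(B_n)\leq kn+1$ for primes $p'\neq p$.
\item If $n$ is large, then $\eta(B_n)\leq3kn$ for all $\eta$ of type II.
\end{enumerate}
\end{lemma}

\begin{proof}
Name the coordinates $a_{ij}$ and $b_i$, where $0\leq i<e$ and $1\leq j\leq p$. Let $\T_e$ consist of the $k$ sets
\[
S_{ij}=\{a_{ij},b_i\},\qquad T_i=\{a_{i1},\dots,a_{ip},b_{i+1}\},
\]
where $b_e$ is omitted from $T_{e-1}$.

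Give the coordinates the positive weights $\omega(a_{ij})=p^i$ and $\omega(b_i)=p^e-p^i$. Every member of $\T_e$ has total weight $p^e$, so $\T_e$ is an antichain. The matrix
\[
\bigl(p^e-\omega([k])\bigr)E_\emptyset+\sum_{l\in[k]}\omega(l)E_{\{l\}}
\]
has entries $p^e-\omega(D(x,x'))$. Thus it fits $B_n$ and has diagonal $p^e$. Lemmas~\ref{lem:poly} and~\ref{lem:theta} give (iii) and (iv).

Next put $g(S_{ij})=p^{e-1-i}$ and $g(T_i)=-p^{e-1-i}$. Then $\sum_Tg(T)=p^e-1$. Moreover $\sum_{T\ni l}g(T)$ equals $p^e$ for $l=b_0$ and equals $0$ for every other coordinate $l$. Let $N_T$ be the Kronecker product with factor $I-J_n$ at the coordinates in $T$ and factor $I$ elsewhere. It is supported on the pairs with $D(x,x')=T$, and
\[
N_T=\sum_{W\subseteq T}(-1)^{|W|}E_{[k]\setminus W}.
\]
So $(1-p^e)I+\sum_Tg(T)N_T$ fits $A_n$, and its diagonal is not divisible by $p$. In its expansion the coefficient of $E_{[k]}=I$ is zero. The coefficients of the $E_U$ with $|U|=k-1$ are zero, except for one that equals $-p^e$. Lemma~\ref{lem:poly} gives (i) and (ii).
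\end{proof}

\begin{proof}[\upshape\bfseries Proof of Theorem~\ref{th:padic}(ii) and (iii)]
Suppose that $\psi\in\X$ lies below $\R^{p,c}$ and $\R^{p',c'}$. If $p'=p$, we may assume $c<c'$, and we put $b=c'$. Otherwise put $b=1$. By \eqref{eq:diag} and Lemma~\ref{lem:chain},
\[
n^k\leq\psi(A_n)\psi(B_n)\leq(c^en^{k-1}+2^kn^{k-2})\,b^{-e}(kn+1).
\]
Letting $n\to\infty$ gives $1\leq(p+1)e\,(c/b)^e$, which is false for large $e$. This proves (ii).

For (iii), fix $e$ and put $k=(p+1)e$. Take $m\geq2^kc^{-e}$ large enough for Lemma~\ref{lem:chain}(iv). Put $n=2^{p+1}m^{k-1}$ and
\[
G=A_m(\T_e)\boxtimes B_n(\T_1).
\]
This graph is vertex-transitive, and $\R^{p,c}(G)\leq2c^em^{k-1}\cdot c^{-1}(p+2)n$. Let $\phi\in\mathbf C$ be comparable with $\eta$, and apply \eqref{eq:lower}. If $\eta$ has type I, then
\[
\phi(G)\geq\phi(B_n(\T_1))\geq n^2/2^{p+1}=m^{k-1}n.
\]
If $\eta$ has type II, then
\[
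\phi(G)\geq\phi(A_m(\T_e))\,\alpha(B_n(\T_1))\geq m^{k-1}n/(3k).
\]
Hence $\beta(G)/\R^{p,c}(G)\geq c^{1-e}/(6(p+1)(p+2)e)$, which tends to infinity with $e$.
\end{proof}

\subsection{An almost maximal gap}
Let $q>1$ be a power of $p$ and put $k=q^2-1$. In this subsection $\T$ is the family of nonempty subsets of $[k]$ whose size is divisible by $q$, and $A_n=A_n(\T)$, $B_n=B_n(\T)$.

\begin{lemma}\label{lem:FW}
There are constants $C$ and $e$, depending only on $q$, such that for all large $n$ and all $0<c<1$,
\begin{enumerate}[label=\upshape(\roman*)]
\item $\R^{p,c}(A_n)\leq Cn^{q-1}+cn^k$, and $\eta(A_n)\leq Cn^{q-1}$ for all $\eta$ of type I,
\item $\R^{p,c}(B_n)\leq Cc^{-e}n^{q-1}$, and $\eta(B_n)\leq Cn^{q-1}$ for all $\eta$ of type II.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t=k-|D(x,x')|$ be the number of agreements. The matrix $\sum_{|U|=j}E_U$ has entries $\binom tj$.

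By Lucas's theorem, $\binom t{q-1}$ is nonzero modulo $p$ exactly when $t\equiv-1\pmod q$, that is, when $q$ divides $|D(x,x')|$. So $\sum_{|U|=q-1}E_U$ fits $A_n$ over every field of characteristic $p$, and its rank is at most $2^kn^{q-1}$. With Lemma~\ref{lem:lift} this gives (i).

For (ii), consider the polynomial of degree $q-1$
\[
h(t)=\binom{(k-t)/q-1}{q-1}=\sum_{j=0}^{q-1}h_j\binom tj.
\]
It vanishes when $k-t\in\{q,2q,\dots,(q-1)q\}$, and $h(k)=\pm1$. Let $t$ be an integer and let $\ell\neq p$ be a prime. Then $(k-t)/q-1$ is an $\ell$-adic integer, and hence so is the binomial coefficient $h(t)$. Thus $h(\ZZ)\subseteq\ZZ[1/p]$. The $h_j$ are finite differences of $h$, so there is an integer $e\geq0$ with $p^eh_j\in\ZZ$ for all $j$. The matrix $\sum_{|U|<q}p^eh_{|U|}E_U$ fits $B_n$ and has diagonal $\pm p^e$. Lemma~\ref{lem:poly} gives all of (ii) except the bound on $\vartheta$.

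Finally, $\T$ is the union of the antichains $\T^{(j)}=\{T:|T|=jq\}$ for $1\leq j\leq q-1$. The diagonal map shows that $B_n\leqslant B_n(\T^{(1)})\boxtimes\dots\boxtimes B_n(\T^{(q-1)})$. By Lemma~\ref{lem:theta}, $\vartheta(B_n)\leq(3\cdot2^kn)^{q-1}$ for large $n$.
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Theorem~\ref{th:gap}]
Choose $q$ with $2/(q+1)<\eps/2$, and then an integer $r\geq1$ with $e/r<\eps/2$. Let $G$ be the following Cayley graph on the $k\times r$ matrices over $\ZZ/m\ZZ$. Two matrices are adjacent if, in their difference,
\begin{itemize}
\item the number of nonzero entries of every column is divisible by $q$, and
\item the number of nonzero rows is not divisible by $q$.
\end{itemize}
Reading a matrix by columns makes it a vertex of $(A_m)^r$. Reading it by rows makes it a vertex of $B_{m^r}$. We have $x\perp x'$ in $G$ exactly when this holds in at least one of these two graphs. Hence
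\[
(A_m)^r\leqslant G,\qquad B_{m^r}\leqslant G,\qquad G\leqslant(A_m)^r\boxtimes B_{m^r}.
\]
We let $m\to\infty$ with $q$ and $r$ fixed. Note that $|G|=m^{kr}$ and $m^{(q-1)r}=|G|^{1/(q+1)}$.

Take $c=m^{-k}=|G|^{-1/r}$. Lemma~\ref{lem:FW} gives
\[
\R^{p,c}(G)\leq(Cm^{q-1}+1)^r\cdot Cc^{-e}m^{(q-1)r}=O\bigl(|G|^{2/(q+1)+e/r}\bigr).
\]
Let $\phi\in\mathbf C$ be comparable with $\eta$. By \eqref{eq:lower} and Lemma~\ref{lem:FW},
\begin{align*}
\phi(G)&\geq\phi(B_{m^r})\geq C^{-1}|G|^{1-1/(q+1)}&&\text{if $\eta$ has type I},\\
\phi(G)&\geq\phi(A_m)^r\geq C^{-r}|G|^{1-1/(q+1)}&&\text{if $\eta$ has type II}.
\end{align*}
Both claims follow for all large $m$.
\end{proof}

\subsection{Entanglement-assisted bounds}\label{sec:example}
Take $p=2$. Let $L$ be the graph on the $63$ root lines of $E_7$ in which orthogonal lines are adjacent. The Weyl group acts transitively on its vertices. Leung, Man\v cinska, Matthews, Ozols and Roy \cite{LMMOR} show that a matrix of rank $7$ over $\FF_2$ fits $L$, and that $\Theta_*(L)=9$.

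The Gram matrix of $63$ roots, one from each line, fits $\overline L$. It is integral and positive semidefinite, with rank $7$ and diagonal $2$. Since $\vartheta$ is at most the dimension of an orthonormal representation \cite{Lovasz}, we get $\eta(\overline L)\leq7$ for all $\eta$ of type II. Put
\[
G_r=L^r\boxtimes B_n(\T_1),\qquad n=8\cdot9^r,
\]
with $\T_1$ from Lemma~\ref{lem:chain}. By \eqref{eq:lower}, a point $\phi\in\mathbf C$ has $\phi(G_r)\geq n^2/8=9^rn$ in the type I case, and $\phi(G_r)\geq(63/7)^rn$ in the type II case. Also $\Theta_*(G_r)\geq9^rn$, because $\Theta_*$ is supermultiplicative and at least $\alpha$. For $c=1/63$, Lemmas~\ref{lem:lift} and~\ref{lem:chain} give $\R^{2,c}(L)\leq8$ and $\R^{2,c}(B_n(\T_1))\leq63(3n+1)$. Altogether
\[
\Theta(G_r)\leq\R^{2,1/63}(G_r)\leq252\cdot8^rn,\qquad\min\{\beta(G_r),\Theta_*(G_r)\}\geq9^rn.
\]
Since $\log|G_r|=O(r)$, the gap is polynomial in the number of vertices.

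\begin{remark}
We do not know whether the points $\R^{p,c}$ and $\R_f^\FF$ are themselves minimal. By Theorem~\ref{th:main}, a single vertex-transitive graph on which one of them violates (5) would yield a spectral point strictly below it.
\end{remark}

\end{document}
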